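\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title{On the Analyticity of Solutions of the Hard-Sphere Boltzmann Equation
up to Exponentially Small Remainders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a decomposition theorem for the spatially inhomogeneous Boltzmann equation for hard
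spheres, far from equilibrium. Suppose that a weak solution has bounded entropy density, a bounded
fourth moment and no vacuum. At distance $L$ from the initial time and from the boundary, it then
agrees up to an error $Ce^{-\lambda L}$ with a function that is analytic in time and space and of
Gevrey class $2$ in velocity. No regularity is assumed, and no initial or boundary condition is
imposed. This extends the decomposition theorem of Mouhot and Villani to inhomogeneous solutions,
and it shows that ancient solutions with these bounds are analytic in time and space. The main step
is an iterated recursive estimate for finite differences whose order is proportional to $L$.
\end{abstract}

\section{Introduction}

A dilute gas may be pictured as a swarm of tiny billiard balls, which fly along straight lines
until they hit each other. The density $F(t,x,v)\ge0$ of balls with position $x\in\R^3$ and velocity
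$v\in\R^3$ obeys the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad Q(f,g)=Q^+(f,g)-f\nu_g .
\end{equation}
The gain term and the collision frequency are
\[
Q^+(f,g)(v)=\frac1{4\pi}\int_{\R^3}\int_{\Sph}|v-v_*|f(v')g(v_*')\dd\sigma\dd v_*,
\qquad \nu_g(v)=\int_{\R^3}|v-v_*|g(v_*)\dd v_*,
\]
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. We ask how much regularity the collisions
produce.

For long-range interactions the collision operator is diffusive. In that case Imbert and Silvestre
\cite{IS} obtained $C^\infty$ estimates at positive times, for hard and moderately soft potentials,
as long as the mass, energy and entropy densities stay bounded and there is no vacuum. Such a
statement is false for hard spheres. Some particles have not yet collided at any given time, and
they carry the singularities of the data with them. Their proportion decays exponentially, however,
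and Lions \cite{Lio} discovered that $Q^+$ is smoothing in $v$, see also \cite{Wen94}. One therefore
expects a solution to be very regular apart from an exponentially small remainder. For solutions
that do not depend on $x$ this was confirmed by Mouhot and Villani.

\begin{theorem}[{\cite[Theorem~5.5]{MV}}]\label{thm:MV}
Let $F(t,v)$ be the energy conserving solution of $\partial_tF=Q(F,F)$ with an initial datum
$0\le F_0\in L^2$ of finite mass and energy. For every $s\ge0$ one can write $F=F^S+F^R$ for
$t\ge1$, where $F^S(t)$ is bounded in $H^s$ and $F^R(t)$ decays exponentially in $L^1$.
\end{theorem}

Further homogeneous results of this kind are in \cite{LM,AGT,AC}. The corresponding results for
inhomogeneous solutions are, to our knowledge, all perturbative. Boudin and Desvillettes \cite{BD}
separated the transported singularities from a part with a fraction of a derivative, for solutions
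near vacuum. Duan, Li and Yang \cite{DLY} did so near a Maxwellian, and Gualdani, Mischler and Mouhot
\cite[Section~5]{GMM} described the singularities of perturbative solutions on the torus. Lin, Wang
and Wu \cite{LWW} refined the mixture lemma of Liu and Yu \cite{LY1} so that it yields any finite
order of regularity for the equation linearized at a Maxwellian, and used it to decompose small
nonlinear perturbations. Nazarov and Zumbrun \cite{NZ} proved that steady planar solutions close to a
Maxwellian are $C^\infty$ in space. Analytic regularity has been propagated from analytic data, see
for instance \cite{CCD}.

This leaves the question whether Theorem~\ref{thm:MV} holds for large inhomogeneous solutions under
macroscopic bounds like those of \cite{IS}. We show that it does, in a local form and with a regular
part that is analytic. Write $z=(t,x)$ and $\jb v=(1+|v|^2)^{1/2}$, and let
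\[
Z_r=\{z=(t,x)\in\R^4: t<0,\ |z|<r\}.
\]
By a \emph{solution} on an open set $\Omega\subset\R^4$ we mean a measurable function $F\ge0$ that
solves \eqref{eq:B} in the sense of distributions on $\Omega\times\R^3$. We assume that
\begin{equation}\label{eq:H}\tag{H}
\int_{\R^3}F\dd v\ge m>0,\qquad \int_{\R^3}F\bigl(\jb v^4+\log_+F\bigr)\dd v\le M
\qquad\text{for a.e. }z\in\Omega .
\end{equation}

\begin{theorem}\label{thm:main}
Given $m,M>0$ and $q\ge10$, there are constants $C,\lambda>0$ and $r_0\in(0,1)$ with the following
property. Let $L\ge1$ and let $F$ be a solution on $Z_L$ that satisfies \eqref{eq:H}. Then
$F=F^S+F^R$ on $Z_{r_0}\times\R^3$, where $F^S$ is smooth,
\begin{equation}\label{eq:analytic}
|\partial_z^\alpha\partial_v^\beta F^S(z,v)|\le C^{1+|\alpha|+|\beta|}\,\alpha!\,(\beta!)^2\,\jb v^{-q}
\qquad\text{for all }\alpha\in\N_0^4,\ \beta\in\N_0^3,
\end{equation}
and
\begin{equation}\label{eq:remainder}
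\int_{Z_{r_0}}\int_{\R^3}|F^R|\jb v^2\dd v\dd z\le Ce^{-\lambda L}.
\end{equation}
\end{theorem}

The bound \eqref{eq:remainder} is optimal up to the value of $\lambda$, see Remark~\ref{rem:sharp}.
If the solution has an infinite past, the remainder disappears.

\begin{corollary}\label{cor:ancient}
Let $T\le\infty$. Every solution on $(-\infty,T)\times\R^3$ that satisfies \eqref{eq:H} agrees almost
everywhere with a smooth function obeying \eqref{eq:analytic} on its whole domain. In particular, the
solution and its density, mean velocity and temperature are real analytic in $(t,x)$.
\end{corollary}

This covers steady, travelling and time-periodic solutions in $\R^3$ of any amplitude, provided they
satisfy \eqref{eq:H}. The shock profiles of \cite{CN,LY2} are examples. By patching the local
decompositions we also obtain the inhomogeneous form of Theorem~\ref{thm:MV}.

\begin{corollary}\label{cor:global}
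Let $D\subset\R^3$ be open, possibly $D=\R^3$, and put
$d(t,x)=\min\{t,\operatorname{dist}(x,\R^3\setminus D)\}$. Let $q\ge10$. Every solution on
$(0,\infty)\times D$ that satisfies \eqref{eq:H} can be written as $F=F^S+F^R$, where
$|\partial_z^\alpha\partial_v^\beta F^S|\le C_{\alpha,\beta}\jb v^{-q}$ for all $\alpha,\beta$, and
\[
\int_{B_1(x)}\int_{\R^3}|F^R(t,y,v)|\jb v^2\dd v\dd y\le Ce^{-\lambda d(t,x)}
\]
for a.e.\ $t$ and all $x$ with $d(t,x)\ge2$. Apart from $\alpha$ and $\beta$, the constants depend
only on $m,M,q$.
\end{corollary}

As in \cite{IS}, the macroscopic bounds are a hypothesis, and we do not claim that they hold for all
data. We use a fourth moment where \cite{IS} uses the energy. On the other hand, the solutions in
\cite{IS} are smooth and rapidly decaying by assumption, whereas weak solutions of merely finite
energy can gain energy from infinite velocities \cite{Wen99}. One step of our proof uses compactness,
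so the constants are not explicit.

\subsection*{Expos\'e of the proof}

Since $F$ has no derivatives, we work with finite differences. Let $\delta$ be a difference operator
in $z$ whose step is a small multiple of $1/N$. A bound of size $2^{-N}$ on $\delta^NF$ for all $N$
would imply analyticity. We prove such a bound for $N\le cL$, after a small correction of $F$, and
this gives analyticity up to an exponentially small error.

Section~\ref{sec:collision} collects estimates for $Q^+$. Section~\ref{sec:linear} shows that a
solution of the linearized equation with measurable coefficients is controlled by one fixed
mollification of itself, plus half of its norm on a larger set. The proof combines velocity averaging
\cite{GLPS}, the compactness of $Q^+$ \cite{Lio,Wen94}, and the change of variables along
characteristics of Vidav \cite{Vid} and Guo \cite{Guo}. That control by low frequencies makes complete
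trajectories regular is a known principle for dissipative systems, see Hale and Raugel \cite{HR}. In
Section~\ref{sec:remainder} we remove an exponentially small part of $F$ and are left with a bounded
approximate solution.

Section~\ref{sec:proof} contains the recursive estimate for the differences of order $n\le N$, which
we close by a majorant argument. One application of the estimate gains too little, so we apply it
repeatedly before majorizing. This device was used for derivatives of critical knots in \cite{SV}.
Here the $n$-th difference needs about $1+\log(N/n)$ repetitions, each of which shrinks the domain by
a fixed amount. The total loss is $O(N)$, which is the reason for the exponential rate.
Section~\ref{sec:consequences} gives some applications, and the passage from differences to analytic
functions is carried out in Appendix~\ref{app:differences}.

\subsection*{Notation}

We fix an exponent $k\ge20$ and put $w(v)=\jb v^{-k}$. In the end we take $k=2q$. For functions of
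$v$ we write
\[
\|h\|=\operatorname*{ess\,sup}_{v}\frac{|h(v)|}{w(v)},\qquad \|h\|_{L^1_s}=\int|h|\jb v^s\dd v,
\]
and for functions of $(z,v)$ we write $\|h\|_r=\operatorname*{ess\,sup}_{z\in Z_r}\|h(z,\cdot)\|$.
Note that $\overline{Z_r}+Z_s\subset Z_{r+s}$. The transport operator is
$\T=\partial_t+v\cdot\nabla_x=\tilde v\cdot\nabla_z$, where $\tilde v=(1,v)$ has length $\jb v$. If
$h$ and $\T h$ are locally integrable, then $h$ has a representative that is absolutely continuous
along almost every line $s\mapsto(z+s\tilde v,v)$. The chain rule and Duhamel's formula hold along
these lines, cf.\ \cite{DL}. The letters $C,c,\lambda$ denote positive constants that may change
from line to line. They never depend on $L$ or on the particular solution.

\section{Decomposition of the collision operator}\label{sec:collision}

The gain term is symmetric in its arguments and has two classical representations. The first is the
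weak form
\begin{equation}\label{eq:weak}
\int Q^+(f,g)\varphi\dd v=\frac1{4\pi}\iint f(u)g(u_*)|u-u_*|\int_{\Sph}\varphi(u')\dd\sigma\dd u\dd u_*,
\end{equation}
with $u'=\frac12(u+u_*)+\frac12|u-u_*|\sigma$. Both $|u-u_*|$ and $\jb{u'}$ are at most
$\jb u\jb{u_*}$. Hence, for $s\ge0$,
\begin{equation}\label{eq:L1}
\|Q^+(f,g)\|_{L^1_s}\le\|f\|_{L^1_{s+1}}\|g\|_{L^1_{s+1}},\qquad |\nu_g(v)|\le\jb v\|g\|_{L^1_1}.
\end{equation}
The second is Carleman's formula \cite{Car},
\begin{equation}\label{eq:carleman}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{g(u_*)}{|v-u_*|}\int_{E(v,u_*)}f(u)\dd\mathcal H^2(u)\dd u_*
=:\iint f(u)g(u_*)\dd\mu_v(u,u_*),
\end{equation}
where $E(v,u_*)$ is the plane through $v$ orthogonal to $v-u_*$. The measure $\mu_v$ is invariant
under the exchange of $u$ and $u_*$. Splitting its support leads to pointwise bounds, as in
\cite{Car,Ark}.

\begin{lemma}\label{lem:gain}
There are $R_*$ and $C$, depending only on $k$, such that all $f,g\ge0$ satisfy
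\begin{align}
Q^+(f,g)&\le\|f\|_{L^\infty}\nu_g+\|g\|_{L^\infty}\nu_f,\label{eq:gain1}\\
Q^+(f,g)(v)&\le C\|f\|\int\frac{g(u)}{|v-u|}\dd u\le C\|f\|\,\|g\|_{L^\infty}^{1/3}\|g\|_{L^1}^{2/3},
\label{eq:gain2}
\end{align}
and, for $|v|\ge R_*$,
\begin{equation}\label{eq:gain3}
\frac{Q^+(f,g)}{w}\le\frac18\bigl(\|f\|\nu_g+\|g\|\nu_f\bigr)
+\frac C{\jb v}\bigl(\|f\|\,\|g\|_{L^1_2}+\|g\|\,\|f\|_{L^1_2}\bigr).
\end{equation}
Consequently, for $f,g$ of any sign,
\begin{equation}\label{eq:bilinear}
|Q^+(f,g)|+|f\nu_g|\le C\|f\|\,\|g\|\,\jb vw .
\end{equation}
\end{lemma}

\begin{proof}
The set $\{u\in E(v,u_*):|u-v|\le|u_*-v|\}$ is a disc of area $\pi|v-u_*|^2$. It contributes at most
$\|f\|_{L^\infty}\nu_g$ to \eqref{eq:carleman}. The rest is treated in the same way after exchanging
$u$ and $u_*$, which proves \eqref{eq:gain1}.

For a plane $E$ at distance $d$ from the origin we have
\begin{equation}\label{eq:plane}
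\int_Ew\dd\mathcal H^2=\frac{2\pi}{k-2}(1+d^2)^{1-k/2}.
\end{equation}
This gives the first inequality in \eqref{eq:gain2}. The integral there is at most
$2\pi\varrho^2\|g\|_{L^\infty}+\varrho^{-1}\|g\|_{L^1}$ for every $\varrho>0$, and the second
inequality follows by optimizing.

For \eqref{eq:gain3}, let $0<\varepsilon<\frac12$ and $|v|\ge1$. The vectors $v$ and $u_*$ have the
same component orthogonal to $v-u_*$, so the distance $d$ of $E(v,u_*)$ from the origin satisfies
$d^2\ge|v|^2-|u_*|^2$. By \eqref{eq:plane}, the region $|u_*|\le\varepsilon\jb v$ contributes at most
\[
\frac2{k-2}(1-\varepsilon^2)^{1-k/2}\Bigl(\frac{\jb v}{|v|-\varepsilon\jb v}\Bigr)^2\|f\|\,\nu_g(v)\,w(v).
\]
Since $\frac2{k-2}\le\frac19$, we can fix $\varepsilon$ and $R_*$ so that this is at most
$\frac18\|f\|\nu_gw$ for $|v|\ge R_*$. The region $|u|\le\varepsilon\jb v$ is symmetric. In the
remaining region we apply \eqref{eq:gain1} to the restrictions of $f$ and $g$ to
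$\{|u|>\varepsilon\jb v\}$. There $f\le\varepsilon^{-k}\|f\|w(v)$ and
$\int_{|u|>\varepsilon\jb v}|v-u|g(u)\dd u\le C\jb v^{-1}\|g\|_{L^1_2}$, and likewise with $f$ and $g$
exchanged. This proves \eqref{eq:gain3}. Finally, \eqref{eq:bilinear} follows from \eqref{eq:L1},
\eqref{eq:gain1} and \eqref{eq:gain3}.
\end{proof}

We express the compactness of the gain term through the seminorm
\[
[h]=\sup_{\|g\|\le1}\|Q^+(g,h)\|_{L^\infty}+\sup_v\frac{|\nu_h(v)|}{\jb v}.
\]
By \eqref{eq:gain2}, \eqref{eq:L1} and H\"older's inequality,
\begin{equation}\label{eq:seminorm}
[h]+\|h\|_{L^1_1}\le C\|h\|^{1/3}\|h\|_{L^1}^{2/3}.
\end{equation}
The next lemma is a variant of Lions' theorem \cite{Lio}. As in \cite{Wen94}, we reduce it to a
Radon transform.

\begin{lemma}\label{lem:compact}
If $\|h_n\|\le1$ and $h_n\to0$ in the sense of distributions on $\R^3$, then $[h_n]\to0$.
\end{lemma}

\begin{proof}
We have $\int h_n\psi\to0$ uniformly for $\psi$ in any precompact subset of $L^1(w\dd u)$. The
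functions $|v-\cdot|/\jb v$ with $v\in\R^3$ form such a set, so $\nu_{h_n}/\jb v\to0$ uniformly.

By \eqref{eq:bilinear} it remains to show that $Q^+(g_n,h_n)(v_n)\to0$ whenever $\|g_n\|\le1$ and
$(v_n)$ is bounded. For $\omega\in\Sph$ put
\[
G_n(\omega)=\int_0^\infty g_n(v_n+s\omega)s\dd s,\qquad H_n(\omega)=\int_0^\infty h_n(v_n+s\omega)s\dd s .
\]
These functions are uniformly bounded. In polar coordinates around $v_n$, formula \eqref{eq:carleman}
reads
\[
Q^+(g_n,h_n)(v_n)=\frac1\pi\int_{\Sph}G_n\,\mathcal RH_n\dd\omega,
\]
where $\mathcal R$ integrates over great circles. For $\varphi\in C(\Sph)$ we have
\[
\int_{\Sph}H_n\varphi\dd\omega=\int h_n(u)\,|u-v_n|^{-1}\varphi\Bigl(\frac{u-v_n}{|u-v_n|}\Bigr)\dd u\to0,
\]
because the test functions again form a precompact set in $L^1(w\dd u)$. Thus $H_n\to0$ weakly in
$L^2(\Sph)$, and $\mathcal RH_n\to0$ strongly by Proposition~\ref{prop:funk}.
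\end{proof}

\section{Estimate of the linearized equation}\label{sec:linear}

Let $\nu(z,v)\ge\nu_0\jb v$ be locally bounded, where $\nu_0>0$, and let $\T h+\nu h=g$ on $Z_{r+d}$.
Duhamel's formula gives, for a.e.\ $(z,v)\in Z_r\times\R^3$,
\begin{equation}\label{eq:duhamel}
|h(z,v)|\le e^{-\nu_0d}\Bigl|h\Bigl(z-\frac{d\,\tilde v}{\jb v},v\Bigr)\Bigr|
+\int_0^{d/\jb v}e^{-\int_0^s\nu(z-s'\tilde v,v)\dd s'}\,|g(z-s\tilde v,v)|\dd s .
\end{equation}
After integration in $v$, this turns smallness in the mean into smallness at each point.

\begin{lemma}\label{lem:dispersion}
If in addition $|h|\le w$ and $|g(z,v)|\le\min\{\phi(z),\jb vw\}$ on $Z_{r+d}$, then
\[
\|h(z,\cdot)\|_{L^1}\le Ce^{-\nu_0d}+C\Bigl(\int_{Z_{r+d}}\phi\dd z\Bigr)^{1/4}
\qquad\text{for a.e. }z\in Z_r ,
\]
with $C$ depending only on $k$.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:duhamel} in $v$ and let $s_0>0$. The times $s\le s_0$ contribute at most $Cs_0$.
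For $s>s_0$ we use $|g|\le\phi$ and substitute $(s,v)\mapsto z-s\tilde v$. This map is injective with
Jacobian $s^3$, so these times contribute at most $s_0^{-3}\int_{Z_{r+d}}\phi$. Now optimize in $s_0$.
\end{proof}

For $\chi\in C_c^\infty(Z_1\times B_1)$ we write
$\chi\star h(z,v)=\iint\chi(y,u)h(z+y,v+u)\dd y\dd u$. The coefficients in the following estimate
are only measurable.

\begin{proposition}\label{prop:linear}
Given $B,\nu_0>0$, there are $R\ge2$, $C>0$ and $\chi\in C_c^\infty(Z_1\times B_1)$ with the following
property. Let $r>0$ and $\gamma\ge0$. Suppose that $\|h\|_{r+R}<\infty$ and that, on $Z_{r+R}\times\R^3$,
\begin{gather}
0\le G\le Bw,\qquad \max\{\nu_G,\nu_0\jb v\}\le\nu\le B\jb v,\notag\\
|\T h+\nu h|\le2|Q^+(G,h)|+G|\nu_h|+\gamma\jb vw .\label{eq:linear}
\end{gather}
Then
\[
\|h\|_r\le\tfrac12\|h\|_{r+R}+C\bigl(\gamma+\|\chi\star h\|_{r+R-1}\bigr).
\]
\end{proposition}

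\begin{proof}
The sets $z_0+Z_1$ with $z_0\in Z_r$ cover $Z_r$. By translation it is therefore enough to prove
$\|h\|_1\le\frac12\|h\|_R+C(\gamma+\|\chi\star h\|_{R-1})$ when the hypotheses hold on $Z_R$.

Fix $0\le\chi_1\in C_c^\infty(Z_1\times B_1)$ with integral one, and let $\chi_n=n^7\chi_1(n\,\cdot)$.
Suppose that the inequality fails for $R=C=n$ and $\chi=\chi_n$, for every $n\ge2$. After
normalization we obtain $h_n,G_n,\nu_n,\gamma_n$ with
\[
\|h_n\|_n=1,\qquad\|h_n\|_1>\tfrac12,\qquad\gamma_n+\|\chi_n\star h_n\|_{n-1}\le\tfrac1n .
\]
The $h_n$ are bounded and $\chi_n$ is an approximate identity. Hence $h_n\to0$ in the sense of
distributions on $\{t<0\}\times\R^3$. Put $g_n=\T h_n+\nu_nh_n$. By \eqref{eq:linear} and
\eqref{eq:bilinear},
\begin{equation}\label{eq:gn}
|g_n(z,v)|\le C\min\bigl\{[h_n(z,\cdot)]+\gamma_n,\ \jb vw\bigr\}.
\end{equation}
In particular $|\T h_n|\le C\jb vw$.

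We apply Theorem~\ref{thm:averaging} after a cutoff in $z$. Together with Rellich's theorem it shows
that $\int h_n\psi\dd v\to0$ in $L^2_{\rm loc}(\{t<0\})$ for every $\psi\in C_c^\infty(\R^3)$. Take a
countable family of such $\psi$ that is dense in $L^1$, and pass to a diagonal subsequence. Then
$h_n(z,\cdot)\to0$ in the sense of distributions for a.e.\ $z$. Lemma~\ref{lem:compact} and dominated
convergence give
\[
\int_{Z_d}[h_n(z,\cdot)]\dd z\to0\qquad\text{for every }d>0 .
\]
Now use \eqref{eq:gn} in Lemma~\ref{lem:dispersion}, and let first $n$ and then $d$ tend to infinity.
We find that $\|h_n(z,\cdot)\|_{L^1}\to0$ essentially uniformly on each $Z_r$. By \eqref{eq:seminorm}
the same is true for $[h_n(z,\cdot)]$ and for $\sup_v\nu_{|h_n|}/\jb v$.

Fix $d$ with $e^{-\nu_0d}<\frac16$. On $Z_{1+d}$ and for $|v|\ge R_*$, the bounds \eqref{eq:linear} and
\eqref{eq:gain3} yield
\[
|g_n|\le\Bigl(\tfrac14\nu_{G_n}+\frac C{\jb v}+o(1)\jb v\Bigr)w .
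\]
This is at most $(\frac13+o(1))\nu_nw$ outside a fixed ball in $v$. Inside that ball $g_n\to0$
uniformly by \eqref{eq:gn}. So $|g_n|\le(\frac13+o(1))\nu_nw$ on all of $Z_{1+d}\times\R^3$, and
\eqref{eq:duhamel} gives $\|h_n\|_1\le e^{-\nu_0d}+\frac13+o(1)$. This contradicts
$\|h_n\|_1>\frac12$.
\end{proof}

\section{The remainder term}\label{sec:remainder}

A solution satisfying \eqref{eq:H} need not be bounded, so Proposition~\ref{prop:linear} cannot be
used yet. In this section we split off the unbounded part. All constants depend only on $m,M,k$.

\subsection{The part of the solution above a barrier}

We compare $F$ with a large multiple of $w$. Related comparison arguments are found in
\cite{GPV,IMS}. Part (iii) of the next lemma rests on Povzner's inequality in the form given by
Bobylev \cite{Bob}.

\begin{lemma}\label{lem:barrier}
There are $\nu_0=\nu_0(m,M)>0$ and $A,\Lambda_0\ge1$ such that the following holds for every
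$F=F(v)\ge0$ with the bounds \eqref{eq:H}. Put $f=\min\{F,Aw\}$, $S=\{F>Aw\}$ and
$\Lambda(v)=\Lambda_0+|v|^3$. Then
\begin{enumerate}
\item[(i)] $\nu_F\ge\nu_f\ge2\nu_0\jb v$,
\item[(ii)] $Q^+(f,f)\le\nu_fAw$,
\item[(iii)] $2\int_SQ^+(h,F)\Lambda\dd v\le\frac67\int h\,\nu_F\Lambda\dd v$ for all $h\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that each statement holds for all large $A$. For $K\ge2$ let
$F^\flat=F\one_{\{F\le K,\,|v|\le K\}}$ and $F^\sharp=F-F^\flat$. Then
$\|F^\sharp\|_{L^1}\le M/\log K+M/K^4$. By the Cauchy--Schwarz inequality,
$\|F^\sharp\|_{L^1_1}\le\eta(K)$, where $\eta$ depends only on $M$ and $\eta(K)\to0$ as $K\to\infty$.

(i) Fix $K$ with $\eta(K)\le m/2$. Choose $\varrho>0$ with $K|B_\varrho|\le m/4$. Then
$\nu_{F^\flat}(v)\ge\max\{m\varrho/4,\ m(|v|-K)/2\}\ge2\nu_0\jb v$ for a suitable $\nu_0$. Moreover
$f\ge F^\flat$ once $A\ge K\jb K^k$.

(ii) By \eqref{eq:gain3} we have $Q^+(f,f)\le Aw(\frac14\nu_f+C\jb v^{-1})$ for $|v|\ge R_*$. In view of
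(i), this proves the claim for $|v|\ge R_1$, with $R_1$ independent of $A$. For $|v|\le R_1$, split
$f=f^\flat+f^\sharp$ along the same sets as $F$. By \eqref{eq:gain1} and \eqref{eq:gain2},
\[
Q^+(f,f)=Q^+(f^\sharp,f^\sharp)+Q^+(f^\flat,f+f^\sharp)\le2A\jb{R_1}\eta(K)+C_KA^{1/3}.
\]
This is at most $\nu_0A\jb{R_1}^{-k}$ if we choose first $K$ and then $A$ large.

(iii) Put $e=|u|^2+|u_*|^2$. When $\sigma$ is uniformly distributed on $\Sph$, the quantity $|u'|^2$
in \eqref{eq:weak} is uniformly distributed on a subinterval of $[0,e]$ with midpoint $e/2$. By
convexity,
\[
\frac2{4\pi}\int_{\Sph}|u'|^3\dd\sigma\le\frac45e^{3/2}\le\frac56|u|^3+C|u_*|^3 .
\]
Since $\int F(u_*)|u-u_*||u_*|^3\dd u_*\le M\jb u$, part (i) gives a constant $\Lambda_0\ge1$ with
\begin{equation}\label{eq:povzner}
2\int Q^+(h,F)|v|^3\dd v\le\int h\,\nu_F\Bigl(\frac56|u|^3+\frac13\Lambda_0\Bigr)\dd u .
\end{equation}
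Choose $R_0$ such that $\frac56|u|^3+\frac73\Lambda_0\le\frac67\Lambda(u)$ for $|u|\ge R_0$. As
$\int Q^+(h,F)=\int h\nu_F$, the claim follows for $h$ supported in $\{|u|\ge R_0\}$.

By linearity it remains to treat $h$ supported in $B_{R_0}$. Then $Q^+(h,F^\flat)$ is supported in
$B_{R_0+K}$, and $S'=S\cap B_{R_0+K}$ has measure at most $M\jb{R_0+K}^k/A$. By \eqref{eq:gain2},
\begin{align*}
2\int_SQ^+(h,F)\dd v
&\le2\int h\,\nu_{F^\sharp}\dd u+C_K\int h(u)\int_{S'}\frac{\dd v}{|v-u|}\dd u\\
&\le\bigl(2\jb{R_0}\eta(K)+C_KA^{-2/3}\bigr)\|h\|_{L^1}.
\end{align*}
For $K$ and then $A$ large this is at most $\frac12\int h\nu_F$. Multiplying by $\Lambda_0$ and adding
\eqref{eq:povzner} gives the claim, even with the factor $\frac56$.
\end{proof}

\begin{lemma}\label{lem:excess}
Let $F$ be a solution on $Z_L$, $L\ge1$, that satisfies \eqref{eq:H}. Then $h=(F-Aw)_+$ obeys
\[
\int_{Z_{L/2}}\|h(z,\cdot)\|_{L^1_4}\dd z\le Ce^{-\lambda L}.
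\]
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:barrier} at each $z$, so that $F=f+h$. The chain rule gives
$\T h=\one_S(Q^+(F,F)-\nu_FF)$. On $S$ we have $\nu_FF=\nu_Fh+\nu_FAw\ge\nu_Fh+Q^+(f,f)$ by (ii).
Therefore
\[
\T h+\nu_Fh\le\one_SQ^+(h,F+f)\le2\,\one_SQ^+(h,F).
\]
By \eqref{eq:H} and \eqref{eq:L1} we may multiply by $\Lambda$ and integrate in $v$. Put
$J=\int h\Lambda\jb v\dd v$, which is bounded, and $\kappa=\nu_0/7$. Then (i) and (iii) yield
\[
\partial_t\int h\Lambda\dd v+\operatorname{div}_x\int vh\Lambda\dd v+2\kappa J\le0\qquad\text{on }Z_L .
\]
We test this with $\zeta(z)=e^{-\kappa|z|}-e^{-\kappa L}$, multiplied by a nonincreasing cutoff in $t$
that vanishes near $t=0$. The derivative of the cutoff produces a term of favourable sign, so the
cutoff can be removed in the limit. Since $|\nabla\zeta|=\kappa(\zeta+e^{-\kappa L})$, we obtain
\[
2\kappa\int_{Z_L}J\zeta\le\kappa\int_{Z_L}J\zeta+CL^4e^{-\kappa L}.
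\]
The lemma follows because $\zeta\ge ce^{-\kappa L/2}$ on $Z_{L/2}$.
\end{proof}

\subsection{A bounded approximate solution}

The truncation $\min\{F,Aw\}$ is close to $F$ only in the mean. Two Picard iterations turn it into a
function that solves \eqref{eq:B} up to a uniformly small error.

\begin{proposition}\label{prop:approx}
There are $B,L_0,\lambda>0$ such that the following holds. If $L\ge L_0$ and $F$ is a solution on $Z_L$
that satisfies \eqref{eq:H}, then there is a function $f$ on $Z_{L/16}\times\R^3$ with
\begin{equation}\label{eq:approx}
0\le f\le Bw,\qquad\nu_f\ge\nu_0\jb v,\qquad|\T f-Q(f,f)|\le\gamma\jb vw,
\end{equation}
where $\gamma=e^{-\lambda L}$, and with $\int_{Z_{L/16}}\|F-f\|_{L^1_2}\dd z\le e^{-\lambda L}$.
\end{proposition}

\begin{proof}
Call a quantity \emph{small} if it is at most $Ce^{-\lambda L}$ for some $C,\lambda>0$. Positive powers
of small quantities are small, and so are their products with powers of $L$. The factor $C$ can be
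removed at the end by decreasing $\lambda$ and increasing $L_0$. In Steps 1 and 2 we use the preceding
results with $k+1$ in place of $k$. This does not affect $\nu_0$.

\emph{Step 1: the first iterate.} Write $\hat\nu_g=\max\{\nu_g,\nu_0\jb v\}$, so that
$|\hat\nu_g-\hat\nu_{g'}|\le|\nu_{g-g'}|$. Let $f_0=\min\{F,A\jb v^{-k-1}\}$ on $Z_L$, and let $f_0=0$ on
the rest of $\{t<0\}$. For $j=0,1$ let $f_{j+1}$ be the solution of
\[
\T f_{j+1}+\hat\nu_{f_j}f_{j+1}=Q^+(f_j,f_j)\qquad\text{on }\{t<0\}
\]
given by Duhamel's integral over the whole backward characteristic. By \eqref{eq:bilinear},
$0\le f_j\le C\jb v^{-k-1}$ for $j=0,1,2$.

On $Z_L$ we have $\hat\nu_{f_0}=\nu_{f_0}$ by Lemma~\ref{lem:barrier}(i). With $h=F-f_0$ it follows that
\[
(\T+\nu_F)(F-f_1)=Q^+(h,F+f_0)-\nu_hf_1 .
\]
By \eqref{eq:L1} and Lemma~\ref{lem:excess}, the right-hand side is small in $L^1(Z_{L/2};L^1_2)$. We
integrate \eqref{eq:duhamel} with $r=d=L/4$ against $\jb v^2\dd v\dd z$. This shows that $F-f_1$, and
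hence also $f_1-f_0$, is small in $L^1(Z_{L/4};L^1_2)$.

\emph{Step 2: the second iterate.} For $j=1,2$ let
\[
e_j=Q^+(f_j,f_j)-\hat\nu_{f_j}f_j-\T f_j
=Q^+(f_j+f_{j-1},f_j-f_{j-1})-(\hat\nu_{f_j}-\hat\nu_{f_{j-1}})f_j .
\]
By \eqref{eq:seminorm} and \eqref{eq:bilinear},
\begin{equation}\label{eq:ej}
|e_j(z,v)|\le C\min\bigl\{\|(f_j-f_{j-1})(z,\cdot)\|_{L^1}^{2/3},\ \jb v^{-k}\bigr\}.
\end{equation}
We have $(\T+\hat\nu_{f_1})(f_2-f_1)=e_1$. By Step 1 and H\"older's inequality, the integral of
$\|f_1-f_0\|_{L^1}^{2/3}$ over $Z_{L/4}$ is small. Lemma~\ref{lem:dispersion} with $r=d=L/8$ shows that
$\|f_2-f_1\|_{L^1}$ is uniformly small on $Z_{L/8}$.

Put $f=f_2$. By the pointwise bounds on $f_1,f_2$ and interpolation, $F-f$ is small in
$L^1(Z_{L/8};L^1_2)$. Since $\min\{a,\jb v^{-k}\}\le a^{1/k}\jb v^{1-k}$, the bound \eqref{eq:ej} gives
\begin{equation}\label{eq:modified}
|\T f+\hat\nu_ff-Q^+(f,f)|=|e_2|\le Ce^{-\lambda L}\jb v^{1-k}\qquad\text{on }Z_{L/8}.
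\end{equation}

\emph{Step 3: the collision frequency.} We return to the exponent $k$. It remains to show that
$\nu_f\ge\nu_0\jb v$ on $Z_{L/16}$, for then $\hat\nu_f=\nu_f$ there. For $a\in Z_1$ let
$f_a=f(\cdot+a,\cdot)$ and set
\[
h_a=f_a-f,\qquad G=\tfrac12(f+f_a),\qquad\nu=\tfrac12(\hat\nu_f+\hat\nu_{f_a}).
\]
Then $Q^+(f_a,f_a)-Q^+(f,f)=2Q^+(G,h_a)$ and
$\hat\nu_{f_a}f_a-\hat\nu_ff=\nu h_a+G(\hat\nu_{f_a}-\hat\nu_f)$. By \eqref{eq:modified}, the function
$h_a$ satisfies the hypotheses of Proposition~\ref{prop:linear} on $Z_{L/8-1}$ with a small $\gamma$.
Moving the translation onto $\chi$ gives $|\chi\star h_a|\le C|a|w$. We apply the proposition
$\lfloor(L/16-1)/R\rfloor$ times and obtain
\[
\|f_a-f\|_{L/16}\le C(|a|+e^{-\lambda L}).
\]
Let $0<\varrho<1$, and let $\bar f(z)$ and $\bar F(z)$ be the averages of $f$ and $F$ over
$z+Z_\varrho$. For a.e.\ $z\in Z_{L/16}$,
\[
\|f(z)-\bar F(z)\|_{L^1_1}\le\|f(z)-\bar f(z)\|_{L^1_1}+\|\bar f(z)-\bar F(z)\|_{L^1_1}
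\le C\varrho+C\varrho^{-4}e^{-\lambda L}.
\]
Choose $\varrho$ and then $L_0$ so that this is at most $\nu_0$. Since $\nu_{\bar F}\ge2\nu_0\jb v$,
the bound \eqref{eq:L1} yields $\nu_f\ge\nu_0\jb v$.
\end{proof}

\section{Proof of the main statement}\label{sec:proof}

\subsection{Recursive estimate and iteration}

We take differences along two families of symmetries, the translations and the Galilean boosts
\[
\tau f(z,v)=f(z+a,v),\qquad\tau f(t,x,v)=f(t,x+tb,v+b).
\]
In both cases $\T\tau=\tau\T$ and $\tau Q(f,g)=Q(\tau f,\tau g)$.

\begin{proposition}\label{prop:differences}
Given $B,\nu_0>0$, there are $K\ge2$ and $\theta\in(0,1)$ such that the following holds for every
integer $N\ge1$. Let $f$ satisfy \eqref{eq:approx} on $Z_{KN}$ with $\gamma\le e^{-KN}$. Let $\tau$ be a
translation with $a\in\overline{Z_{\theta/N}}$ or a boost with $|b|\le\theta/N^2$. Then
\[
\|(\tau-1)^Nf\|_1\le2^{-N}.
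\]
\end{proposition}

\begin{proof}
We shall choose $\theta_1\in(0,1)$, then $K$, and finally $\theta=\theta_1/K$. With this choice, $\tau$
moves the points of $Z_{KN}\times\R^3$ by at most $\ell=\theta_1/N$ in each of the variables $z$ and
$v$, and it does not increase $t$. The constants $C$ and $C_1$ below are independent of $\theta_1$,
$K$ and $N$.

For $j\le N$ the map $\tau^j$ moves each variable by at most $1$. Writing $\delta=\tau-1$, we therefore
have
\begin{equation}\label{eq:shift}
\|\tau^jg\|_r\le2^k\|g\|_{r+1},\qquad\|\chi\star\delta g\|_r\le C_\chi\,\ell\,\|g\|_{r+2},
\end{equation}
as long as the radii do not exceed $KN$. For the second bound we move $\tau$ onto $\chi$ by a change of
variables with unit Jacobian. In the case of a boost, this replaces $\chi(y_0,y',u)$ by
$\chi(y_0,y'-(t+y_0)b,u-b)$.

\emph{Step 1: the recursive estimate.} Put $a_n(r)=\|\delta^nf\|_r$ for $0\le n\le N$ and $r\le KN-1$.
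The discrete Leibniz rule reads
\[
\delta^nQ(f,f)=\sum_{j=0}^n\binom njQ(\delta^jf,\tau^j\delta^{n-j}f)
=\sum_{j=0}^n\binom njQ(\tau^j\delta^{n-j}f,\delta^jf).
\]
Let $n\ge1$, $h=\delta^nf$ and $G=\frac12(f+\tau^nf)$. In the mean of the two sums, the terms with
$j=0$ and $j=n$ add up to $Q(h,G)+Q(G,h)$. Hence
\[
\T h+\nu_Gh=2Q^+(G,h)-G\nu_h+g_n .
\]
By \eqref{eq:bilinear}, \eqref{eq:shift} and \eqref{eq:approx}, the error satisfies on $Z_r$
\[
|g_n|\le C\Bigl(\sum_{j=1}^{n-1}\binom nja_j(r+1)a_{n-j}(r+1)+2^n\gamma\Bigr)\jb vw .
\]
Moreover $0\le G\le2^kBw$ and $\frac12\nu_0\jb v\le\nu_G\le C\jb v$. We apply
Proposition~\ref{prop:linear} with $\nu=\nu_G$, and estimate $\chi\star\delta(\delta^{n-1}f)$ by
\eqref{eq:shift}. With $r'=r+R+1\le KN-1$ this gives
\begin{equation}\label{eq:recursion}
a_n(r)\le\tfrac12a_n(r')+C_1\Bigl(\ell\,a_{n-1}(r')+\sum_{j=1}^{n-1}\binom nja_j(r')a_{n-j}(r')+2^n\gamma\Bigr).
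\end{equation}
We take $C_1\ge2^k+1$, so that by \eqref{eq:shift} also
\begin{equation}\label{eq:trivial}
a_n(r)\le C_1a_{n-1}(r+1).
\end{equation}

\emph{Step 2: iteration.} For $1\le n\le N$ let $p_n$ be the least integer with
$2^{-p_n}\le\theta_1n/N$. Define
\[
r_0'=KN-1,\qquad r_n'=r_{n-1}'-1-p_n(R+1).
\]
Since $N^N/N!\le e^N$,
\[
\sum_{n=1}^Np_n\le N\bigl(1+\log_2\theta_1^{-1}\bigr)+\log_2\frac{N^N}{N!}
\le N\bigl(3+\log_2\theta_1^{-1}\bigr).
\]
Thus $r_N'\ge1$ if $K$ is large in terms of $\theta_1$ and $R$.

Abbreviate $A_n=a_n(r_n')$. Starting from $r=r_n'$, we apply \eqref{eq:recursion} $p_n$ times and then
\eqref{eq:trivial} once. All lower order terms are evaluated at radii at most $r_{n-1}'$. As each $a_j$
is nondecreasing, we get
\[
A_n\le2^{-p_n}C_1A_{n-1}+2C_1\Bigl(\ell A_{n-1}+\sum_{j=1}^{n-1}\binom njA_jA_{n-j}+2^n\gamma\Bigr).
\]

\emph{Step 3: the majorant.} In terms of $y_n=A_nN^n/n!$ the last inequality implies
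\[
y_n\le3C_1\theta_1y_{n-1}+2C_1\sum_{j=1}^{n-1}y_jy_{n-j}+2C_1\gamma\frac{(2N)^n}{n!},\qquad y_0\le B .
\]
The partial sums $Y_n=y_1+\dots+y_n$, with $Y_0=0$, therefore satisfy
\[
Y_n\le3C_1\theta_1(B+Y_{n-1})+2C_1Y_{n-1}^2+2C_1e^{(2-K)N}.
\]
Let $\varepsilon=1/(6C_1)$. Fix $\theta_1$ with $3C_1\theta_1(B+1)\le\varepsilon/3$. Then fix $K$ as
required in Step 2 and with $2C_1e^{2-K}\le\varepsilon/3$. By induction, $Y_n\le\varepsilon$ for all
$n\le N$. Using $N!/N^N\le2^{1-N}$, we conclude that
$\|\delta^Nf\|_1\le A_N\le\varepsilon N!/N^N\le2^{-N}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=2q$. Take $B,\nu_0,\lambda$ from Proposition~\ref{prop:approx} and $K,\theta$ from
Proposition~\ref{prop:differences}, and put $r_0=\theta/4$. For $L$ in a bounded range we may choose
$F^S=0$, so assume that $L$ is large. Let $f$ be the function of Proposition~\ref{prop:approx}. Put
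$N_*=\lfloor cL\rfloor\ge1$, with $c$ so small that $KN_*\le\min\{\lambda L,\ L/16-2\}$. Then
Proposition~\ref{prop:differences} applies to $f(\cdot+y,\cdot)$ for every $y\in\overline{Z_2}$ and
every $N\le N_*$.

Let $0\le\varphi\in C_c^\infty(Z_1)$ have integral one, and put
$\tilde f(z,v)=\int\varphi(y)f(z+y,v)\dd y$. We choose the support of $\varphi$ so close to the origin
that $\int_{Z_1}\|f-\tilde f\|_{L^1_2}\dd z\le e^{-\lambda L}$. Then $0\le\tilde f\le Bw$, and
$\tilde f/w$ is Lipschitz in $z$ up to $t=0$, uniformly in $v$. The size of the Lipschitz constant will
not be used.

For $z_0\in\overline{Z_1}$, the function $\tilde f(\cdot+z_0,\cdot)$ is an average of the translates
considered above. So it satisfies the conclusion of Proposition~\ref{prop:differences}. By continuity
we may evaluate that conclusion at $z=0$, where a boost acts on $v$ alone. This gives \eqref{eq:diffz}
and \eqref{eq:diffv} at the point $z_0$. Lemma~\ref{lem:synthesis} now provides a function $F^S$ with
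\eqref{eq:analytic} and $\|\tilde f-F^S\|_{L^1_2}\le Ce^{-cN_*}$ on $Z_{r_0}$. Writing
\[
F^R=(F-f)+(f-\tilde f)+(\tilde f-F^S),
\]
we obtain \eqref{eq:remainder}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ancient}]
Fix $z_0=(t_0,x_0)$ with $t_0<T$. Theorem~\ref{thm:main} applies on $z_0+Z_L$ for every $L$. As
$L\to\infty$, the regular parts converge to $F$ in $L^1((z_0+Z_{r_0})\times\R^3)$. They satisfy
\eqref{eq:analytic} uniformly, so the same bounds hold for $F$ by the Arzel\`a--Ascoli theorem. The
sets $z_0+Z_{r_0}$ cover the domain. The statement about the macroscopic fields follows by integrating
in $v$, since the density is at least $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Extend $d$ by zero to $\R^4$. It is then $1$-Lipschitz. Choose a lattice $(z_i)$ such that the sets
$z_i+Z_{r_0}$ cover $\R^4$, and a subordinate partition of unity $(\varphi_i)$ consisting of translates
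of one smooth function. If $d(z_i)\ge1$, let $F_i^S$ be given by Theorem~\ref{thm:main} on
$z_i+Z_{d(z_i)}$. Otherwise let $F_i^S=0$. Then $F^S=\sum_i\varphi_iF_i^S$ has the stated derivative
bounds, and $F^R=\sum_i\varphi_i(F-F_i^S)$.

Let $d(t,x)\ge2$, and let $\zeta$ be a standard cutoff between $B_1(x)$ and $B_2(x)$. Put
$E(s)=\iint\zeta(y)|F^R(s,y,v)|\jb v^2\dd v\dd y$. By \eqref{eq:remainder} we have
$\int_t^{t+1}E\le Ce^{-\lambda d(t,x)}$, the bound being trivial when $d(t,x)\le5$. By \eqref{eq:H} and
\eqref{eq:L1}, the functions $\T F^R$ and $\jb vF^R$ are bounded in $L^1_2$ uniformly in $z$. Hence $E$
is bounded and has a representative with Lipschitz constant at most $C$. For this representative
$E(t)^2\le C\int_t^{t+1}E$, which completes the proof.
\end{proof}

\section{Some consequences for gas flows}\label{sec:consequences}

We first describe the long-time behaviour of a solution in the whole space. Such a solution has
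infinite mass and need not approach an equilibrium.

\begin{corollary}
Let $F$ be a solution on $(0,\infty)\times\R^3$ that satisfies \eqref{eq:H}, and let $z_n=(t_n,x_n)$
with $t_n\to\infty$. Then a subsequence of $F(\cdot+z_n,\cdot)$ converges in
$L^1_{\rm loc}(\R^4;L^1_2)$ to a solution on $\R^4$ that obeys \eqref{eq:analytic}.
\end{corollary}

\begin{proof}
In Corollary~\ref{cor:global}, the translates of $F^R$ tend to zero and those of $F^S$ are precompact.
The limit solves \eqref{eq:B} by \eqref{eq:L1}. It satisfies \eqref{eq:H} by the strong convergence and
Fatou's lemma. Now apply Corollary~\ref{cor:ancient}.
\end{proof}

Next, an ancient solution is determined by its state in any small region at a single time.

\begin{corollary}
Let $F$ and $\tilde F$ be solutions on $(-\infty,T)\times\R^3$ that satisfy \eqref{eq:H}. If their smooth
representatives agree on $\{t_0\}\times U\times\R^3$ for some $t_0<T$ and some nonempty open set $U$,
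then $F=\tilde F$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:ancient} and \eqref{eq:bilinear} we may differentiate the equation:
\[
\partial_t^{n+1}F=-v\cdot\nabla_x\partial_t^nF+\sum_{j=0}^n\binom njQ(\partial_t^jF,\partial_t^{n-j}F).
\]
By induction, all derivatives of $F-\tilde F$ in $z$ vanish on $\{t_0\}\times U\times\R^3$. For each $v$
the identity theorem gives $F(\cdot,v)=\tilde F(\cdot,v)$.
\end{proof}

\begin{remark}
Let $F$ solve $\T F=\varepsilon^{-1}Q(F,F)$, where $\varepsilon$ is the Knudsen number. Then
$F(\varepsilon z,v)$ solves \eqref{eq:B}, and \eqref{eq:H} is unchanged. So at a fixed distance $d$ from
the initial time and the walls, $F$ is analytic with a radius of order $\varepsilon$, up to an error
$Ce^{-\lambda d/\varepsilon}$ in the mean. Ancient solutions satisfy
$|\partial_z^\alpha F|\le C(C/\varepsilon)^{|\alpha|}\alpha!\jb v^{-q}$. A rescaled shock profile
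\cite{CN,LY2} shows that the power of $\varepsilon$ cannot be improved.
\end{remark}

\begin{remark}\label{rem:sharp}
In general the remainder in Theorem~\ref{thm:main} does not decay faster than exponentially. For
$0<\varrho<1/e$ let $F$ be the energy conserving homogeneous solution with
\[
F(-L,v)=e^{-|v|^2}+\frac{\one_{B_\varrho}(v)}{|B_\varrho|\log(1/\varrho)} .
\]
The conservation laws, the $H$-theorem and the uniform propagation of moments \cite{Bob,MV} give
\eqref{eq:H}, with $m,M$ independent of $\varrho$ and $L$. On $B_\varrho$ we have $\nu_F\le2M$. Hence
$\int_{B_\varrho}F(t,v)\dd v\ge e^{-2ML}/\log(1/\varrho)$ for $-L<t<0$. On the other hand,
\eqref{eq:analytic} implies $\int_{B_\varrho}|F^S|\dd v\le C\varrho^3$. With $\varrho=e^{-ML}$ and $L$
large, the left-hand side of \eqref{eq:remainder} is therefore at least $cL^{-1}e^{-2ML}$.
\end{remark}

\appendix

\section{Finite differences and analytic functions}\label{app:differences}

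We need Whitney's approximation theorem with a constant that does not depend on the order.

\begin{theorem}[Whitney, Sendov \cite{Sen}]\label{thm:whitney}
Let $\phi$ be continuous on a compact interval $I$ and let $N\ge1$. There is a polynomial $p$ of degree
less than $N$ with
\[
\max_I|\phi-p|\le6\sup\Bigl\{\Bigl|\sum_{j=0}^N(-1)^j\binom Nj\phi(s+ja)\Bigr|:s,\ s+Na\in I\Bigr\}.
\]
\end{theorem}

The following lemma is a truncated form of Bernstein's description of analytic functions by their
Chebyshev coefficients.

\begin{lemma}\label{lem:synthesis}
Let $\theta\in(0,1)$ and $N_*\in\N$. Let $f$ be measurable on $\overline{Z_2}\times\R^3$ and continuous
in $z$, with $|f|\le Bw$. Suppose that for all $z\in\overline{Z_1}$ and $1\le N\le N_*$,
\begin{align}
\Bigl\|\sum_{j=0}^N(-1)^j\binom Njf(z+ja,\cdot)\Bigr\|&\le2^{-N}
&&\text{for }a\in\overline{Z_{\theta/N}},\label{eq:diffz}\\
\Bigl\|\sum_{j=0}^N(-1)^j\binom Njf(z,\cdot+jb)\Bigr\|&\le2^{-N}
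&&\text{for }|b|\le\theta/N^2.\label{eq:diffv}
\end{align}
Then there is a smooth function $F^S$ on $Z_{\theta/4}\times\R^3$ that satisfies \eqref{eq:analytic} with
$q=k/2$, and $\|(f-F^S)(z,\cdot)\|_{L^1_2}\le Ce^{-cN_*}$ for $z\in Z_{\theta/4}$. The constants depend
only on $B,\theta,k$.
\end{lemma}

\begin{proof}
\emph{Step 1: time and space.} The cube $\mathcal C=[-\theta/2,0]\times[-\theta/4,\theta/4]^3$ contains
$Z_{\theta/4}$ and lies in $\overline{Z_1}$. By continuity in $z$, the exceptional set of velocities in
\eqref{eq:diffz} can be chosen independently of $z$ and $a$. Fix $v$ outside this set, and let
$N\le N_*$. By Theorem~\ref{thm:whitney}, on every coordinate segment of $\mathcal C$ the function
$f(\cdot,v)$ is within $6\cdot2^{-N}w(v)$ of a polynomial of degree less than $N$.

For $n\in\N_0^4$ let $\mathsf T_n(z)$ be the tensor product Chebyshev polynomial of $\mathcal C$, and
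write $|n|_\infty=\max_in_i$. Let $c_n(v)$ be the corresponding coefficient of $f(\cdot,v)$. It is the
integral of $f(\cdot,v)$ against a signed measure of total variation at most $16$. By orthogonality in a
variable with $n_i=|n|_\infty$,
\begin{equation}\label{eq:cheb}
|c_n|\le C2^{-|n|_\infty}w\qquad\text{for }|n|_\infty\le N_* .
\end{equation}
Let $P_i$ be the Chebyshev projection onto degrees less than $N_*$ in the $i$-th variable, and let
$P=P_1P_2P_3P_4$. Each $P_i$ has norm at most $2N_*$ on bounded functions and reproduces polynomials of
degree less than $N_*$. From $1-P=\sum_iP_1\cdots P_{i-1}(1-P_i)$ we obtain
\begin{equation}\label{eq:Perror}
|f-Pf|\le CN_*^42^{-N_*}w\qquad\text{on }\mathcal C .
\end{equation}

\emph{Step 2: velocity.} Each $c_n$ satisfies \eqref{eq:diffv} with an additional factor $16$. By
Plancherel's theorem,
\[
\int|e^{ib\cdot\xi}-1|^{2N}|\hat c_n(\xi)|^2\dd\xi\le C4^{-N}\qquad\text{for }|b|\le\theta/N^2 .
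\]
The proportion of $b$ in this ball with $|e^{ib\cdot\xi}-1|\ge1$ depends only on $\theta|\xi|/N^2$, and it
tends to $\frac23$ as this number tends to infinity. So it is at least $\frac12$ for $|\xi|\ge\kappa N^2$,
with some $\kappa=\kappa(\theta)\ge1$. Averaging over $b$ gives
$\|\hat c_n\|_{L^2(|\xi|\ge\kappa N^2)}\le C2^{-N}$ for $0\le N\le N_*$. Hence
\begin{equation}\label{eq:tail}
\|\hat c_n\|_{L^2(|\xi|\ge\varrho)}\le Ce^{-c\sqrt\varrho}\qquad\text{for }0\le\varrho\le N_*^2 .
\end{equation}

\emph{Step 3: the regular part.} Let $1=\sum_{j\ge0}\Delta_j$ be a smooth radial Littlewood--Paley
decomposition in $v$. The symbol of $\Delta_0$ is supported in $|\xi|\le2$, and that of $\Delta_j$,
$j\ge1$, in $2^{j-1}\le|\xi|\le2^{j+1}$. Define
\[
F^S(z,v)=\sum_{|n|_\infty<N_*}\ \sum_{2^j\le N_*^2}\mathsf T_n(z)\,\Delta_jc_n(v).
\]
The convolution kernel of $\partial^\beta\Delta_j$ has $L^1_k$ norm at most $C^{1+|\beta|}2^{j|\beta|}$.
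Together with \eqref{eq:cheb} this gives the first of the following two bounds. The second comes from
\eqref{eq:tail} and the Cauchy--Schwarz inequality. For the indices in the sum,
\begin{align*}
|\partial^\beta\Delta_jc_n|
&\le C^{1+|\beta|}2^{j|\beta|}\min\bigl\{2^{-|n|_\infty}w,\ e^{-2c2^{j/2}}\bigr\}\\
&\le C^{1+|\beta|}2^{j|\beta|}e^{-c2^{j/2}}\,2^{-|n|_\infty/2}\jb v^{-k/2}.
\end{align*}
The sum over $j$ is controlled by
\[
\sum_{j\ge0}2^{j|\beta|}e^{-c2^{j/2}}\le C^{1+|\beta|}(2|\beta|)!\le C^{1+|\beta|}(\beta!)^2 .
\]
On the product of the Bernstein ellipses with parameter $2^{1/16}$ around the sides of $\mathcal C$ we
have $|\mathsf T_n|\le2^{|n|_\infty/4}$. Cauchy's estimates then give
$|\partial^\alpha\mathsf T_n|\le C^{1+|\alpha|}\alpha!\,2^{|n|_\infty/4}$ on $\mathcal C$. Summing over $n$
proves \eqref{eq:analytic}.

Finally, $g=Pf-F^S$ contains only frequencies $|\xi|\ge N_*^2/2$. By \eqref{eq:tail},
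$\|g(z,\cdot)\|_{L^2}\le CN_*^4e^{-cN_*}$. Also $|g|\le C\jb v^{-10}$. By H\"older's inequality,
\[
\|g\|_{L^1_2}\le\|g\|_{L^2}^{1/2}\Bigl(\int|g|^{2/3}\jb v^{8/3}\dd v\Bigr)^{3/4}\le Ce^{-cN_*}.
\]
Together with \eqref{eq:Perror} this finishes the proof.
\end{proof}

\section{Two compactness results}

\begin{theorem}[Velocity averaging \cite{GLPS}]\label{thm:averaging}
Let $\psi\in C_c^\infty(\R^3)$. If $h$ and $\T h$ belong to $L^2(\R^4\times\R^3)$, then
\[
\Bigl\|\int h\psi\dd v\Bigr\|_{H^{1/2}(\R^4)}\le C_\psi\bigl(\|h\|_{L^2}+\|\T h\|_{L^2}\bigr).
\]
\end{theorem}

\begin{proposition}\label{prop:funk}
The Funk transform $\mathcal RH(\omega)=\int_{\Sph\cap\,\omega^\perp}H\dd\mathcal H^1$ is a compact
operator on $L^2(\Sph)$.
\end{proposition}

Indeed, $\mathcal R$ acts on spherical harmonics of degree $l$ as multiplication by $2\pi P_l(0)$, where
$P_l$ is the Legendre polynomial \cite[Section~3.4]{Gro}, and $P_l(0)\to0$ as $l\to\infty$.

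\end{document}
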